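# Collapsing rings and singular spheres of every codimension for the harmonic map flow into $S^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dávila, del Pino, Pesce and Wei constructed harmonic map flows from axisymmetric domains in $\mathbb R^3$ into $S^2$ that blow up on a circle. They asked whether the circle can instead collapse to a point. We show that it can, in every smooth bounded domain, with no symmetry assumption. The ring has radius $\sqrt{2(T-t)}$ and thickness asymptotic to $c(T-t)|\log(T-t)|^{-1-\frac25\sqrt{2\pi/e}}$. This result and theirs are special cases of one theorem: in every dimension $n$, the flow can blow up exactly on a point or on a round sphere of any dimension up to $n-2$, at each of an infinite sequence of explicit rates.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be a smooth bounded domain. We study maps $u:\overline\Omega\times[0,T)\to S^2$ satisfying
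$$u_t=\Delta u+|\nabla u|^2u\ \text{ in }\Omega,\qquad u=e_3\ \text{ on }\partial\Omega. \tag{1.1}$$
The standard bubble is $W(y)=(2y,|y|^2-1)/(1+|y|^2)$, $y\in\mathbb R^2$.

### Previous results

For $n=2$, van den Berg, Hulshof and King [1] predicted bubbling at the rates $(T-t)^L|\log(T-t)|^{-2L/(2L-1)}$. Raphaël and Schweyer [2] constructed them for corotational maps on $\mathbb R^2$. Dávila, del Pino and Wei [3] obtained $L=1$ in arbitrary planar domains.

For $n=3$, Grotowski [4] proved blow-up on an unspecified subset of a symmetry axis. Dávila, del Pino, Pesce and Wei [5] constructed solutions in axisymmetric domains that blow up on a prescribed circle of radius $r_0>0$, at the rate $L=1$. They posed two problems: treat the collapsing case $r_0=0$, and lift the symmetry assumption, possibly obtaining other blow-up sets.

Collapsing tubes have since been constructed for the supercritical semilinear heat equation, under symmetry assumptions [6, 7]. I know of no such result for (1.1).

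### The theorem

Fix $n\ge2$ and $0\le d\le n-2$. Put $m=n-d$ and write $x=(x',x'')\in\mathbb R^{m-1}\times\mathbb R^{d+1}$.

* If $d=0$, let $\Omega$ be **any** smooth bounded domain containing $\Gamma=\{0\}$, and put $z=x''$.
* If $d\ge1$, let $\Omega$ be invariant under rotations of $x''$ and contain the $d$-sphere $\Gamma=\{x'=0,\ |x''|=r_0\}$, where $r_0>0$. Put $z=|x''|-R_0(t)$, with $R_0(t)=\sqrt{r_0^2+2d(T-t)}$.

Define
$$\mathbf z(x,t)=(x',z)\ \text{ if }m=2,\qquad \mathbf z(x,t)=\Big(|x'|-\sqrt{2(m-2)(T-t)},\ z\Big)\ \text{ if }m\ge3 .$$

To define the rates, write $y=(y',y_m)\in\mathbb R^m$ and set
$$\mathcal L_0=\Delta-\tfrac12y\cdot\nabla,\qquad d\gamma=(4\pi)^{-m/2}e^{-|y|^2/4}dy,$$
$$r_*=\sqrt{2(m-2)},\qquad \Sigma=\{|y'|=r_*,\ y_m=0\}.$$
For $m\ge3$, a function is *axisymmetric* if it depends only on $(|y'|,y_m)$. For $m=2$, every function is called axisymmetric.

Let $k\ge1$ be an integer, odd if $m=2$, and put $\kappa=k/2$. Let $\{H_j\}$ be a real $L^2(\gamma)$-orthonormal basis of the axisymmetric eigenfunctions of $-\mathcal L_0$ with eigenvalue $\kappa$. Set
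$$\beta=\frac{\Lambda}{2\kappa(\kappa+\mu)}\sum_j|\nabla H_j|^2\Big|_\Sigma,\qquad
(\Lambda,\mu)=\begin{cases}(1,\frac12),&m=2,\\ \Big(|S^{m-2}|\big(\frac{m-2}{2\pi e}\big)^{\frac{m-2}2},\frac34\Big),&m\ge3.\end{cases}\tag{1.2}$$
For $m\ge3$, $\Lambda$ is the Gaussian area of the self-shrinking sphere $\Sigma$.

We have $\beta>0$. Indeed, let $h_j$ be the one-variable Hermite eigenfunctions. The eigenfunctions $h_k(y_m)$ for odd $k$, and $(|y'|^2-2(m-1))h_{k-2}(y_m)$ for even $k$, have nonzero gradient on $\Sigma$.

**Theorem.** *There is $c>0$ such that, for all sufficiently small $T>0$, problem (1.1) has a smooth solution on $\overline\Omega\times[0,T)$ that blows up at time $T$ exactly on $\Gamma$. With*
$$\lambda(t)=c\,\frac{(T-t)^{(k+1)/2}}{|\log(T-t)|^{1+\beta}},$$
*the following hold as $t\to T$.*

1. *$u(t)\to u_*$ in $C^\infty_{\rm loc}(\Omega\setminus\Gamma)$, where $u_*$ is Lipschitz on $\overline\Omega$ and equals $e_3$ on $\Gamma$.*
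2. *$\|u-W(\mathbf z/\lambda)-(u_*-e_3)\|_{L^\infty(\Omega)}\to0$, and $\lambda\|\nabla u\|_{L^\infty(\Omega)}\to2\sqrt2$.*
3. *If $m=2$, then $|\nabla u|^2dx\rightharpoonup|\nabla u_*|^2dx+8\pi\mathcal H^{n-2}|_\Gamma$. If $m\ge3$, then $u(t)\to u_*$ in $H^1(\Omega)$.*

For $m=2$, Mehler's formula gives $\sum_j|\nabla H_j(0)|^2=(k+1)/2$, so $\beta=1/k$. For $m\ge3$ and $k=1$, the only eigenfunction is $y_m/\sqrt2$, so $\beta=2\Lambda/5$.

The case $(n,d,k)=(3,1,1)$ is the main theorem of [5]. The following cases are new.

* **Collapsing rings.** The case $(n,d)=(3,0)$ solves the problem $r_0=0$ of [5], with no symmetry of $\Omega$. For $k=1$ the exponent is $\beta=\frac25\sqrt{2\pi/e}$.
* **Other blow-up sets.** Spheres of every codimension $m\ge2$ occur, in every dimension.
* **Infinitely many rates.** These occur in every case. In particular, all the rates of [1] occur on the circle of [5] and in arbitrary planar domains.

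For $d\ge1$ we still assume that $\Omega$ has the rotational symmetry of $\Gamma$. We make no claim about stability.

### Method

We do not use the gluing scheme of [3, 5]. Section 3 constructs a model solution on $\mathbb R^m$. It controls $\bar\partial u$ by the maximum principle and recovers $u$ by the Carleman similarity principle. Sections 4 and 5 transplant the model solution to $\Omega$.

Several ideas are borrowed. The favourable sign in the Bochner formula for $\bar\partial u$ is used by Song and Waldron [8]. The matrix similarity principle appears in [9]. Shooting on Hermite modes goes back to Herrero–Velázquez, Bricmont–Kupiainen and Merle–Zaag; see [10]. Transplanting a singularity by shooting is in the spirit of Stolarski [11]. The proof itself uses only standard elliptic and parabolic theory (see [12]) and the Brouwer degree.

## 2. Preliminaries

Fix a smooth nonincreasing cutoff $\chi$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,\infty)$. Write $\langle y\rangle=(1+|y|^2)^{1/2}$.

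### 2.1 The model equation

Put $X=(x',z)\in\mathbb R^m$. Near $\Gamma$, for maps depending only on $(X,t)$, equation (1.1) reads
$$u_t=\Delta_Xu+\tilde b\,u_z+|\nabla_Xu|^2u,\qquad \tilde b=\chi\Big(\frac{2|z|}{r_0}\Big)\Big(\frac d{R_0+z}-\frac d{R_0}\Big), \tag{2.1}$$
with $\tilde b=0$ if $d=0$. We consider (2.1) on all of $\mathbb R^m$. In the variables $y=X/\sqrt{T-t}$ and $\tau=-\log(T-t)$ it becomes
$$u_\tau=\mathcal Lu+|\nabla u|^2u,\qquad \mathcal L=\mathcal L_0+b_0(y_m,\tau)\,\partial_{y_m}. \tag{2.2}$$
This equation is independent of $T$, and
$$|b_0|\lesssim\min(e^{-\tau}|y_m|,|y_m|^{-1}),\quad |\partial_\tau b_0|\lesssim e^{-\tau}|y_m|,\quad |\partial_{y_m}^jb_0|\lesssim_j e^{-\tau}\ \ (j\ge1).$$

Let $r=|y'|$. Put $\zeta=\zeta_1+i\zeta_2=(r-r_*)+iy_m$ if $m\ge3$, and $\zeta=y_1+iy_2$ if $m=2$. Write
$$s=|\zeta|,\qquad B_\rho=\{s<\rho\},\qquad \partial=\partial_\zeta,\qquad \bar\partial=\partial_{\bar\zeta}.$$
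A bare $\chi$ means $\chi(s)$. On axisymmetric functions,
$$d\gamma=w\,d\zeta,\qquad \mathcal L=\Delta_\zeta+b_1(\zeta_1)\partial_1+b_2(\zeta_2,\tau)\partial_2,$$
where $d\zeta$ is planar Lebesgue measure. Direct computation gives
$$w(0)=\frac\Lambda{4\pi},\quad \nabla w(0)=0,\quad b_j(0)=0,\quad b_j'(0)\le-\tfrac14,\quad b_1'(0)+b_2'(0)=-2\mu+O(e^{-\tau}). \tag{2.3}$$
We write $b=(b_1,b_2)$ and $B=b_1+ib_2$.

Where $0<u^3<1$, the function $\vartheta=\arccos u^3$ is a subsolution:
$$(\partial_\tau-\mathcal L)\vartheta=-\cot\vartheta\,(|\nabla u|^2-|\nabla\vartheta|^2)\le0. \tag{2.4}$$
The functions $\mathcal B_j=e^{-j\tau/2}(|y|^j-|y|^{j-1})$ satisfy
$$(\partial_\tau-\mathcal L)\mathcal B_j=e^{-j\tau/2}\big(\tfrac12|y|^{j-1}+O(|y|^{j-2})\big).$$
Fix $R\ge r_*+3$ so that $\mathcal B_1$ and $\mathcal B_k$ are supersolutions on $\{|y|\ge R\}$.

### 2.2 Identities

Let $u$ be an axisymmetric solution of (2.2), and write $u_j=\partial_{\zeta_j}u$. Identify $e_3^\perp$ with $\mathbb C$. For $V\in\mathbb R^3$ put $V^h=V^1+iV^2$, and set $v=u^h$.

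A *section* is a vector field $V\perp u$. Let $\Pi$ be the projection onto $u^\perp$. For sections put $D=\Pi\nabla$ and $\mathbf iV=u\times V$. Define
$$q=u_1+\mathbf iu_2,\qquad \hat q=u_1-\mathbf iu_2,\qquad J=u\cdot(u_1\times u_2).$$
Then
$$|\nabla u|^2=2J+|q|^2,\qquad u_j\cdot u_l=\tfrac12|\nabla u|^2\delta_{jl}+O(|q||\nabla u|), \tag{2.5}$$
$$\mathcal T:=\Delta_\zeta u+|\nabla u|^2u=\partial_1q-\partial_2(u\times q)+|q|^2u. \tag{2.6}$$

Let $\Box$ be the covariant version of $\partial_\tau-\mathcal L$. The linearized operator is
$$\mathcal PV=\Pi(\partial_\tau-\mathcal L)V-|\nabla u|^2V=\Box V-\tfrac12|\nabla u|^2V+\tfrac12q\hat q\,\overline V, \tag{2.7}$$
where the last product is computed in any unit complex frame. Differentiating (2.2) and rotating the target give
$$\mathcal Pu_j=b_j'u_j,\qquad \mathcal P(e_3\times u)=0.$$
For any $\mathbb R^3$-valued function $\Phi$, the product rule gives
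$$\begin{aligned}D_j(\Phi\times u)&=\partial_j\Phi\times u+(\Phi\cdot u)\,\mathbf iu_j,\\ \mathcal P(\Phi\times u)&=((\partial_\tau-\mathcal L)\Phi)\times u-2\,\mathsf T[\Phi],\qquad \mathsf T[\Phi]:=\sum_j(\partial_j\Phi\cdot u)\,\mathbf iu_j.\end{aligned} \tag{2.8}$$

Since $|\hat q|^2=2|\nabla u|^2-|q|^2$, (2.7) yields
$$\Box q+\tfrac12|\nabla u|^2q=\tfrac12|q|^2q+b_1'u_1+\mathbf ib_2'u_2 .$$
We cancel most of the last two terms by setting
$$\tilde q=q+\tfrac12(b_2-\mathbf ib_1)(e_3\times u).$$
By (2.8), the cross term in $\Box(\tilde q-q)$ is $-u^3(b_1'u_1+\mathbf ib_2'u_2)$. Kato's inequality therefore gives, on $B_1$ and where $\tilde q\ne0$,
$$\big(\partial_\tau-\mathcal L+\tfrac12|\nabla u|^2\big)|\tilde q|\lesssim|q|^3+|u-e_3|^2|\nabla u|+s|v||\nabla u|^2+|v|. \tag{2.9}$$

### 2.3 Two lemmas

**Lemma 1.** *There is $\delta_*>0$ with the following property. Let $u$ be a smooth solution of (2.1) on $\{|X-X_0|\le\rho\}\times[t_1,t_0]$, where $\rho\le1$ and $t_0-t_1\le\rho^2$. Suppose $|u-e|\le\delta\le\delta_*$ for some $e\in S^2$. If $t_0-t_1<\rho^2$, suppose also that $\rho^j|\nabla^ju(t_1)|\le C_j\delta$ for $j\ge1$. Then*
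$$\rho^j|\nabla^ju(X_0,t_0)|\le C_j'\delta\qquad(j\ge1),$$
*where each $C'_j$ depends on finitely many of the $C_l$.*

This is the standard small-oscillation estimate. Bernstein's argument applied to $|\nabla u|^2/(u\cdot e-\frac12)^2$ bounds $\rho|\nabla u|$ on a smaller cylinder. Then $u-e$ solves a linear system with bounded coefficients, and $L^p$ and Schauder estimates apply.

We use the stereographic coordinate $f$, defined by $u=(2f,1-|f|^2)/(1+|f|^2)$. Then $|q|=4|\bar\partial f|/(1+|f|^2)$. Let $W_{p,\xi}$ be the map with $f=p/(\zeta-\xi)$.

**Lemma 2.** *Let $u:\overline{B_1}\to S^2$ be smooth and let $\delta$ be small. Suppose that $|q|\le\delta$ on $B_1$, that $|u-e_3|\le\delta$ for $s\ge\frac12$, and that $u$ has degree one over $-e_3$. Then $|u-W_{p,\xi}|\le C\delta$ on $B_1$ for some $p\neq0$ and $\xi\in B_{1/2}$, with $C$ universal.*

*Proof.* Lift $u$ to a smooth unit vector $\Psi=(\Psi_1,\Psi_2)\in\mathbb C^2$ with $f=\Psi_1/\Psi_2$. The component of $\bar\partial\Psi$ orthogonal to $\Psi$ has length $|q|/4$. Hence $\bar\partial\Psi=c\Psi+M\Psi$, with a smooth scalar $c$ and a smooth matrix $M$ satisfying $|M|\le\delta$.

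The Cauchy transform $\mathcal C$ is bounded on $L^\infty(B_1)$. So the equation $G=\mathrm{Id}-\mathcal C(GM)$ has a continuous solution $G=\mathrm{Id}+O(\delta)$. The vector $e^{-\mathcal Cc}G\Psi$ is holomorphic and nowhere zero. The ratio $F$ of its components is meromorphic and lies at spherical distance $O(\delta)$ from $f$.

By the degree assumption, $F=p/(\zeta-\xi)+F_0$ with $F_0$ holomorphic. Since $|F|\lesssim\delta$ for $s\ge\frac12$, Cauchy's formula and the maximum principle give $|p|+|F_0|\lesssim\delta$. Removing $F_0$ changes the map by $O(\delta)$. ∎

## 3. The model solution

Put
$$\varepsilon=\varepsilon(\tau)=e^{-\kappa\tau}\tau^{-1-\beta},\qquad \sigma=\sqrt{s^2+\varepsilon^2},\qquad H=-\frac{2\Lambda}\beta\sum_j\partial H_j(0)\,H_j .$$
Here evaluation at $0$ means at $\zeta=0$. By (1.2),
$$\bar\partial H(0)=-\kappa(\kappa+\mu). \tag{3.1}$$

Decompose $v$ orthogonally in $L^2(\gamma;\mathbb C)$ as
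$$v=v_-+v_0+aH+v_+ .$$
The terms $v_-$ and $v_+$ collect the eigenvalues of $-\mathcal L_0$ below and above $\kappa$. The term $v_0$ has eigenvalue $\kappa$ and is orthogonal to $H$. Define
$$Z=\frac{\zeta}{\sigma^2}\chi(\tau s),\qquad I=\int vZ\,d\zeta,\qquad \Theta=\frac I{4\pi\kappa}-a,\qquad \Xi=\frac1{8\pi}\int|\nabla u|^2\zeta\chi\,d\zeta.$$
The unstable coordinates are
$$\mathcal Y=\Big(\frac{v_-}{\varepsilon\tau^{1/4}},\ \frac{v_0}{\varepsilon\tau^{1/4}},\ \frac\Theta{\varepsilon\tau^{3/4}},\ \frac\Xi{\varepsilon^{3/2}}\Big).$$
This vector lies in a finite-dimensional space. We give that space the maximum of the norms of the four components.

We choose a small $\delta_0$, then a large $A$, then a large initial time $\tau_0$. In this section, implicit constants are independent of $\tau_0$. They are also independent of $A$ unless a subscript says otherwise. The symbol $o(1)$ refers to $\tau_0\to\infty$.

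### 3.1 Initial data and bootstrap assumptions

Let $\theta=(\theta_-,\theta_0,\theta_p,\theta_\xi)$ lie in the same space as $\mathcal Y$, with $\|\theta\|\le2$. At $\tau=\tau_0$ put $P=\tau\varepsilon H+\varepsilon\tau^{1/4}(\theta_-+\theta_0)$ and
$$f=\frac{\varepsilon(1+\tau^{-1/4}\theta_p)\,\chi}{\zeta-\varepsilon^{3/2}\theta_\xi}+\frac12\Big[\chi(|y|/\tau)\,P-\chi\,\frac{\log\sigma}{\log\varepsilon}\,\big(P-P(0)\big)\Big].$$
This defines a smooth map equal to $e_3$ for $|y|\ge\tau_0$. Direct differentiation gives the following at $\tau=\tau_0$, for each $j\ge0$.

* **(I1)** $\sup|u-W_{\varepsilon,0}|=o(1)$. Also $\sigma^j|\nabla^j(u-e_3)|\lesssim\varepsilon/\sigma+\tau\varepsilon$ for $s\le2$, and $|\nabla^j(u-e_3)|\lesssim\tau\varepsilon\langle y\rangle^k$ for $s\ge\frac12$.
* **(I2)** $\sigma^j|\nabla^j(v-P)|\lesssim\varepsilon/\sigma$ for $|y|\le R+1$, and $\|v-P\|_{L^2(\{s\ge1\},\gamma)}\lesssim\varepsilon$.
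* **(I3)** $|q|\lesssim\varepsilon(1+\log(\sigma/\varepsilon))$ on $B_1$, and $|\bar\partial(v-P)|\lesssim\varepsilon\log(2/s)$ for $\varepsilon^{1/4}\le s\le1$.

For (I3), note that $1-\log\sigma/\log\varepsilon=\log(\sigma/\varepsilon)/|\log\varepsilon|$ and that $|\log\varepsilon|\sim\kappa\tau$.

Let $u$ solve (2.2) with this datum. Consider an interval starting at $\tau_0$ on which $\|\mathcal Y\|\le1$ and the following hold.

* **(H1)** $|u-W_{\varepsilon,0}|\le\delta_0$ on $\mathbb R^m$.
* **(H2)** $|q|\le A\tau\varepsilon$ on $B_1$, and $|u-e_3|\le A\tau\varepsilon$ for $\frac12\le s\le2$.
* **(H3)** $|u-e_3|\le e^{-\kappa\tau}\langle y\rangle^k$ for $s\ge\frac12$.

At $\tau_0$, (H1)–(H3) hold with their right sides halved. We show that this persists, and that $\mathcal Y$ can only cross the unit sphere outwards.

### 3.2 Structure of the solution

This subsection uses only (H1)–(H3).

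Lemma 2 provides $\mathsf W=W_{p,\xi}$ with
$$|u-\mathsf W|\lesssim A\tau\varepsilon\qquad(s\le2). \tag{3.2}$$
Compare with (H1) at $\zeta=\xi$ and at $\zeta=\varepsilon$. For small $\delta_0$ this gives $|\xi|/\varepsilon+|p/\varepsilon-1|\le\frac12$. We never differentiate $p$ or $\xi$.

Put $\omega=\varepsilon/\sigma+A\tau\varepsilon$. Apply Lemma 1 on cylinders whose radius, in $y$-units, is a small multiple of $\min(\sigma,1)$. By (H1), $u$ has small oscillation on them. Where $\omega$ or the bound in (H3) is small, take $e=e_3$. We obtain, for every $j\geq0$,
$$\begin{aligned}\sigma^j|\nabla^j(u-e_3)|&\lesssim_j\omega&&(s\le\tfrac54),\\ |\nabla^j(u-e_3)|&\lesssim_j\min(1,e^{-\kappa\tau}\langle y\rangle^k)&&(s\ge\tfrac12).\end{aligned} \tag{3.3}$$
In particular, $u$ cannot become singular while (H1)–(H3) hold.

On discs of radius $\sigma/10$, interpolate (3.2) and (H2) with the bounds (3.3) of high order. This gives
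$$|\nabla(u-\mathsf W)|+|\nabla q|\le\varepsilon^{9/10}/\sigma\quad\text{on }B_1. \tag{3.4}$$
By (3.2) we also have
$$v=2p\bar\zeta/\sigma^2+O(\varepsilon^2/\sigma^2+A\tau\varepsilon)\quad\text{on }B_1. \tag{3.5}$$
Integrating, we find $I=4\pi p\log\frac1{\tau\varepsilon}+O_A(\varepsilon)$.

The density $|\nabla\mathsf W|^2=8|p|^2/(|p|^2+|\zeta-\xi|^2)^2$ has mass $8\pi$ and barycentre $\xi$. Using (3.4), we conclude that
$$\Theta=\tau p-a+O_A(\varepsilon\log\tau),\qquad \Xi=\xi+O(\varepsilon^{9/5}). \tag{3.6}$$
At $\tau_0$ these computations apply with the pole and residue of the explicit datum. Together with (I2), they give
$$\mathcal Y(\tau_0)=\theta+o(1),\qquad a(\tau_0)=\tau_0\varepsilon+O(\varepsilon), \tag{3.7}$$
uniformly for $\|\theta\|\le2$.

### 3.3 The source term

Let $\phi=u-\mathsf W$ and $\bar u=(u+\mathsf W)/2$. We have $|\nabla u|^2u=2u_1\times u_2+|q|^2u$ and
$$u_1\times u_2-\mathsf W_1\times\mathsf W_2=\partial_1(\phi\times\bar u_2)+\partial_2(\bar u_1\times\phi).$$
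Both $\|\phi\|_{L^\infty(B_1)}$ and $\|\nabla\bar u\|_{L^1(B_1)}$ are $O_A(\tau\varepsilon)$. Hence, for $\psi\in C^1_c(B_1)$,
$$\int|\nabla u|^2v\,\psi\,d\zeta=\int\frac{16|p|^2p\,\overline{(\zeta-\xi)}}{(|p|^2+|\zeta-\xi|^2)^3}\,\psi\,d\zeta+O_A(\tau^2\varepsilon^2)\|\psi\|_{C^1}. \tag{3.8}$$
The kernel has mean zero, so the right side is $O(\varepsilon)\|\psi\|_{C^1}$. By Taylor's formula it also equals $8\pi p\,\partial\psi(0)+O_A(\tau^2\varepsilon^2)\|\psi\|_{C^2}$.

Let $S=(\partial_\tau-\mathcal L_0)v=|\nabla u|^2v+b_0\partial_{y_m}v$. For axisymmetric $\varphi$, apply (3.8) with $\psi=\chi w\varphi$. By (3.3), the rest of $S$ has size $O(\varepsilon e^{-\tau/4})$, in $L^1$ on $B_1$ and in $L^2(\gamma)$ outside. Therefore
$$\Big|\int S\varphi\,d\gamma\Big|\lesssim\varepsilon\big(\|\varphi\|_{C^1(B_1)}+\|\varphi\|_{L^2(\gamma)}\big), \tag{3.9}$$
and, by (2.3),
$$\int SH_j\,d\gamma=2\Lambda p\,\partial H_j(0)+O(\varepsilon e^{-\tau/4}).$$
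It follows that
$$\dot a=-\kappa a-\beta p+O(\varepsilon e^{-\tau/4}),\quad \dot v_0=-\kappa v_0+O(\varepsilon e^{-\tau/4}),\quad \dot v_-=\mathcal L_0v_-+O(\varepsilon). \tag{3.10}$$

Since $\|\mathcal Y\|\le1$, (3.6) gives $p=a/\tau+O(\varepsilon\tau^{-1/4})$. As $\tau\varepsilon=e^{-\kappa\tau}\tau^{-\beta}$, we obtain
$$\frac d{d\tau}\frac a{\tau\varepsilon}=O(\tau^{-5/4}),\qquad \frac p\varepsilon=\frac a{\tau\varepsilon}+O(\tau^{-1/4})=1+o(1),\qquad |\xi|\lesssim\varepsilon^{3/2}. \tag{3.11}$$

### 3.4 The outer region

Put $g=v-aH$. We claim that
$$\|g\|_{L^{3/2}(\gamma)}\lesssim\varepsilon\tau^{1/4}. \tag{3.12}$$
Since $\|\mathcal Y\|\le1$, it suffices to estimate $v_+$.

Let $\varphi$ be axisymmetric with $\|\varphi\|_{L^3(\gamma)}\le1$. Put $\varphi^t=e^{t\mathcal L_0}\varphi_+$, where $\varphi_+$ is its part with eigenvalues above $\kappa$. Then $\|\varphi^t\|_{L^3(\gamma)}\lesssim1$ and $\|\varphi^t\|_{L^2(\gamma)}\le e^{-(\kappa+1/2)t}$. Interior estimates in the two variables $\zeta_1,\zeta_2$ give
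$$\|\varphi^t\|_{L^3(B_1)}\lesssim e^{-(\kappa+1/2)t},\qquad \|\varphi^t\|_{C^1(B_1)}\lesssim(1+t^{-5/6})e^{-(\kappa+1/2)t}.$$
By Duhamel's formula, (I2) and (3.9),
$$\Big|\int v_+\varphi\,d\gamma\Big|\lesssim\varepsilon(\tau_0)e^{-(\kappa+\frac12)(\tau-\tau_0)}+\int_0^{\tau-\tau_0}\varepsilon(\tau-t)(1+t^{-5/6})e^{-(\kappa+\frac12)t}dt\lesssim\varepsilon(\tau).$$
This proves (3.12).

Next,
$$(\partial_\tau-\mathcal L)g=F:=|\nabla u|^2v-(\dot a+\kappa a)H+ab_0\partial_{y_m}H.$$
By (3.3) and (3.10), $|F|+|\nabla F|\lesssim\varepsilon$ for $s\ge\frac12\varepsilon^{1/4}$ and $|y|\le R+1$. Apply local linear estimates at scale $s$, using (I2) near the initial time. They give
$$|g|+s|\nabla g|\lesssim\varepsilon\tau^{1/4}s^{-4/3}\qquad(s\ge\varepsilon^{1/4},\ |y|\le R). \tag{3.13}$$
For $\tau_0$ large in terms of $A$, it follows that
$$|u-e_3|+|\nabla u|\lesssim\tau\varepsilon\qquad(s\ge1/A,\ |y|\le R), \tag{3.14}$$
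with a constant independent of $A$. This improves the second part of (H2).

On $\{|y|\ge R\}$, compare $\vartheta$ with $C\tau_0^{-\beta}\mathcal B_k$, using (2.4), (3.14) and (I1). Together with (3.14), this improves (H3).

Comparing $\vartheta$ with a constant gives $|u-e_3|=o(1)$ for $s\ge2$. Together with (3.2) and (3.11), this improves (H1).

### 3.5 Estimates for $q$

By (3.4), $|\nabla u|\gtrsim\varepsilon/\sigma^2$ when $\sigma\le\varepsilon^{1/2}$. Hence, for some $c_0\in(0,1]$,
$$\tfrac12|\nabla u|^2\ge c_0\varepsilon^2\sigma^{-4}-1\quad\text{on }B_1.$$
Put $L=3/c_0+\log(\sigma/\varepsilon)$. On $B_{1/A}$ use the barrier $\mathcal B=\varepsilon L\,(3-A\sigma)$. We have
$$\Delta_\zeta L=2\varepsilon^2/\sigma^4,\quad \Delta_\zeta\sigma\ge1/\sigma,\quad \nabla L\cdot\nabla\sigma\ge0,\quad |(\partial_\tau-b\cdot\nabla)\mathcal B|\lesssim\varepsilon L.$$
The function $L/\sigma$ is decreasing in $\sigma$, so $L/\sigma\gtrsim A\tau$ on $B_{1/A}$. For large $A$ it follows that
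$$\big(\partial_\tau-\mathcal L+\tfrac12|\nabla u|^2\big)\mathcal B\ \ge\ \frac{\varepsilon^3}{\sigma^4}+\frac{A\varepsilon L}{2\sigma}\ \gtrsim\ \frac{\varepsilon^3}{\sigma^4}+\omega .$$

By (H2) and (3.3), the right side of (2.9) is $O(\varepsilon^3\sigma^{-4}+\omega)$. Also $|\tilde q-q|\lesssim s\omega\lesssim\varepsilon L$ on $B_{1/A}$. On the parabolic boundary, $|\tilde q|\lesssim\mathcal B$ by (I3) and (3.14). The maximum principle, together with (3.14) for $s\ge1/A$, now gives
$$|q|\lesssim\varepsilon L\lesssim\tau\varepsilon\quad\text{on }B_1. \tag{3.15}$$
The constants are independent of $A$, so this improves the rest of (H2). **We now fix $A$**, and from here on constants may depend on it.

We also need the leading term of $q$:
$$|q^h-2a\bar\partial H|\lesssim\varepsilon\tau^{7/16}\log(2/s)\quad\text{on }B_1. \tag{3.16}$$
For $s\le\varepsilon^{1/4}$ this follows from (3.15). For $s\ge\varepsilon^{1/4}$ we have $q^h=2\bar\partial v+O(\omega^2/\sigma)=2\bar\partial v+O(\varepsilon)$, so we must bound $\bar\partial g$.

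Put $\tilde g=2\bar\partial g+\frac12Bg$. The first derivatives of $g$ cancel in its equation:
$$(\partial_\tau-\mathcal L)\tilde g=2\bar\partial F+\tfrac12BF+\tfrac12g\,(\partial_\tau-\mathcal L)B=O(\varepsilon\tau^{1/4}s^{-4/3}).$$
For a small fixed $\rho_1$ and $s\le\rho_1$,
$$(\partial_\tau-\mathcal L)\big[\varepsilon\tau^{1/4}\big(\log(1/s)-s^{1/2}\big)\big]\gtrsim\varepsilon\tau^{1/4}s^{-3/2}.$$
A fixed multiple of the bracket dominates $|\tilde g|$ on the parabolic boundary of $\{\varepsilon^{1/4}\le s\le\rho_1\}$. This follows from (3.15) on the inner boundary, (3.13) on the outer boundary, and (I2)–(I3) at the initial time. Hence
$$|\tilde g|\lesssim\varepsilon\tau^{1/4}\log(2/s).$$
By (3.13), this bound extends to $\rho_1\le s\le1$. Finally,
$$s|g|\lesssim\varepsilon+\min(\tau\varepsilon s,\ \varepsilon\tau^{1/4}s^{-1/3})\lesssim\varepsilon\tau^{7/16}.$$
This proves (3.16).

### 3.6 The equations for $\Theta$ and $\Xi$

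We have
$$\dot I=\int\big(\mathcal T^hZ+(b\cdot\nabla v)Z+vZ_\tau\big)d\zeta.$$
The last term is $O(\varepsilon)$, because $|Z_\tau|\lesssim\varepsilon^2\sigma^{-3}+(\tau\sigma)^{-1}$.

For the first term use (2.6) and $(u\times q)^h=iq^h+O(\omega|q|)$. By (3.15), $\int\omega|q||\nabla Z|\,d\zeta\lesssim\varepsilon$. Thus
$$\int\mathcal T^hZ\,d\zeta=-2\int q^h\,\partial Z\,d\zeta+O(\varepsilon),\qquad \partial Z=\frac{\varepsilon^2}{\sigma^4}\chi(\tau s)+\frac{\tau s\,\chi'(\tau s)}{2\sigma^2}.$$
The first part of $\partial Z$ contributes $O(\varepsilon)$, again by (3.15). The second part is supported where $s\sim1/\tau$, has one sign, and has integral $-\pi+O(\tau^2\varepsilon^2)$. By (3.16),
$$\int\mathcal T^hZ\,d\zeta=4\pi a\,\bar\partial H(0)+O(\varepsilon\tau^{1/2}).$$

For the drift term, note that $|\operatorname{div}(bZ)|\lesssim1/\sigma$. After integrating by parts, (3.5) lets us replace $v$ by $2p\bar\zeta/\sigma^2$ with error $O(\varepsilon)$. By (2.3), the angular mean of $B\bar\zeta$ is $-\mu s^2+O(s^3+e^{-\tau}s^2)$. Hence
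$$\int(b\cdot\nabla v)Z\,d\zeta=-2p\int\frac{B\bar\zeta\,s^2}{\sigma^6}\chi(\tau s)\,d\zeta+O(\varepsilon)=\mu I+O(\varepsilon).$$
Combining these with (3.1) and (3.10), we obtain
$$\dot\Theta=\mu\Theta+O(\varepsilon\tau^{1/2}). \tag{3.17}$$

Now let $\varphi=\zeta_j\chi$ and $\Xi=\Xi_1+i\Xi_2$. Then
$$4\pi\dot\Xi_j=-\int\varphi\,u_\tau\cdot\mathcal T\,d\zeta-\sum_l\int(\mathcal T+b\cdot\nabla u)\cdot u_l\,\partial_l\varphi\,d\zeta .$$
We estimate the three contributions.

* By (2.6) and (3.4), $|u_\tau|+|\mathcal T|\lesssim\varepsilon^{9/10}/\sigma$. So the first integral is $O(\varepsilon^{9/5})$.
* We have $\mathcal T\cdot u_l=\sum_h\partial_h(u_h\cdot u_l-\frac12|\nabla u|^2\delta_{hl})$, and $\nabla^2\varphi=0$ on $B_{1/2}$. So this term contributes $O(\tau^2\varepsilon^2)$.
* By (2.5) and $b\cdot\nabla\varphi=b_j'(0)\varphi+O(s^2)$, the drift contributes $-4\pi b_j'(0)\Xi_j+O(\tau^2\varepsilon^2)$.

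Therefore
$$\dot\Xi_j=-b_j'(0)\,\Xi_j+O(\varepsilon^{9/5}). \tag{3.18}$$

### 3.7 Shooting

Suppose one of the four components of $\mathcal Y$ has norm $1$. By (3.10), (3.17) and (3.18), the derivative of that norm is at least, respectively,
$$\tfrac12-o(1),\qquad \frac{\beta+3/4}{\tau}-Ce^{-\tau/4},\qquad \kappa+\mu-o(1),\qquad \tfrac14-o(1).$$
All four are positive.

Let $\tau_e(\theta)$ be the first time at which $\|\mathcal Y\|\ge1$. By continuity and the improvements above, the solution exists and satisfies (H1)–(H3) up to that time.

Suppose $\tau_e(\theta)<\infty$ for all $\|\theta\|\le2$. Strict outward crossing and continuous dependence on the data make $\theta\mapsto\mathcal Y(\tau_e(\theta))$ continuous. This map never vanishes. On $\|\theta\|=2$ we have $\tau_e=\tau_0$, and the map equals $\theta+o(1)$ by (3.7). This contradicts the homotopy invariance of the Brouwer degree. We have proved the following.

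**Proposition 3.** *Equation (2.2) has a smooth axisymmetric solution $U$ on $\mathbb R^m\times[\tau_0,\infty)$ that satisfies (H1)–(H3) and all the estimates above. By (3.11), $p/\varepsilon\to\alpha\ne0$ and $\xi/\varepsilon\to0$ as $\tau\to\infty$.*

## 4. The linearized flow without symmetry

Fix $U$. From now on, sections, $q$ and $\mathcal P$ refer to $U$. Constants may depend on $U$, and $o(1)$ refers to $\tau\to\infty$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and real inner product of $L^2(\gamma)$.

For sections $V,V'$ over $\mathbb R^m$, one of which has compact support, integration by parts gives
$$\frac d{d\tau}\langle V,V'\rangle=\langle\mathcal PV,V'\rangle+\langle V,\mathcal PV'\rangle-2Q(V,V'), \tag{4.1}$$
where $Q$ is the symmetric form with
$$Q(V)=\int\Big(|DV|^2-\tfrac12|\nabla U|^2|V|^2+\tfrac12(q\hat q\overline V)\cdot V+\tfrac12\big(\partial_{y_m}b_0-\tfrac12y_mb_0\big)|V|^2\Big)d\gamma .$$

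For $m\ge3$, expand sections in real normalized spherical harmonics $Y$ of $y'/r$. Their eigenvalues are $\nu=l(l+m-3)$, $l\ge0$. Put $\bar\nu=\nu/r_*^2$. A *sector* consists of the sections $VY$ with $V$ axisymmetric and $Y$ fixed. Sectors are orthogonal for $\langle\cdot,\cdot\rangle$ and $Q$, and $\mathcal P$ preserves them. For $m=2$ there is one sector, with $Y=1$ and $\nu=\bar\nu=0$.

### 4.1 The quadratic form

Let $\bar D=D_1+\mathbf iD_2$. From $[D_1,D_2]=-\mathbf iJ$ we get
$$|DV|^2-J|V|^2=|\bar DV|^2+\tfrac12\Delta_\zeta|V|^2-\partial_1(V\cdot\bar DV)+\partial_2(V\cdot\mathbf i\bar DV).$$
Multiply by $\chi w$ and integrate:
$$\begin{aligned}Q(VY)={}&\int\Big((1-\chi)|DV|^2+\chi|\bar DV|^2+\frac\nu{r^2}|V|^2+\mathcal V(V,V)\Big)w\,d\zeta\\&+\int\Big(\tfrac12\Delta_\zeta(\chi w)|V|^2+\partial_1(\chi w)\,V\cdot\bar DV-\partial_2(\chi w)\,V\cdot\mathbf i\bar DV\Big)d\zeta .\end{aligned}\tag{4.2}$$
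Here $\mathcal V$ collects the remaining zeroth-order terms. By (3.3) and (3.15), $|q||\nabla U|\lesssim1$. With (2.5), this shows that $\mathcal V$ is uniformly bounded. It tends to zero pointwise off $\Sigma$.

Put
$$\|V\|_*^2=\int\big(|V|^2+(1-\chi)|DV|^2+\chi|\bar DV|^2\big)d\gamma.$$
Then, with constants independent of the sector,
$$Q(VY)\ge\tfrac12\|V\|_*^2+\nu\|V/r\|^2-C\|V\|^2,\qquad \big\||y|V\big\|\lesssim\|V\|_*. \tag{4.3}$$
The second bound is the Gaussian inequality $\||y|h\|\lesssim\|h\|+\|\nabla h\|$, applied to $h=(1-\chi)|V|$.

### 4.2 Four concentrated sections

Define
$$\psi_1=c_1\chi U_1,\qquad \psi_2=\mathbf i\psi_1,\qquad \psi_3=\frac{c_3\chi}{\varepsilon\sqrt\tau}\,(e_3+aH)\times U,\qquad \psi_4=\mathbf i\psi_3 .$$
For suitable constants $c_1,c_3>0$, they have the following property.

**(P)** The $\psi_j$ are asymptotically orthonormal, and their $L^2$ mass concentrates at $\zeta=0$. Moreover $\|\bar D\psi_j\|\to0$, and $\psi_j,D\psi_j\to0$ uniformly for $s\ge\frac12$.

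For $\psi_1$, this follows from (3.3), (3.4) and $\bar DU_1=D_1q$.

For $\psi_3$, write
$$(e_3+aH)\times U=e_3\times g+aH\times(U-e_3).$$
Interpolating (3.12) with (3.2) gives $\|g-\mathsf W^h\|_{L^2(B_1)}\lesssim\varepsilon\tau^{7/16}$. On the other hand, $\|\chi\mathsf W^h\|^2/(\varepsilon^2\tau)$ has a positive limit, and its mass concentrates at $0$. By (2.8),
$$\big|\bar D\big((e_3+aH)\times U\big)\big|\lesssim|q^h-2a\bar\partial H|+\tau\varepsilon\omega .$$
Now (3.16) and (3.13) give the remaining limits. Finally, $|\langle\psi_j,\psi_l\rangle|\lesssim\tau^{-1/2}$ for $j\le2<l$.

For $\mathbf c\in\mathbb R^4$ write $\mathbf c\cdot\psi=\sum_j\mathbf c_j\psi_j$.

**Lemma 4.** *For large $\tau$, every axisymmetric section can be written as $V=\mathbf c\cdot\psi+V^\sharp$ with*
$$|\mathbf c|+\|V^\sharp\|_{L^4(B_1)}\lesssim\|V\|_*.$$

*Proof.* The section $\mathbf e_0=\varepsilon^{-1}\Pi\,\partial_1\mathsf W$ satisfies $|\mathbf e_0|\sim\sigma^{-2}$ on $B_1$. If $U$ were equal to $\mathsf W$, we would have $\bar D\mathbf e_0=0$. So (3.2) gives $\bar D\mathbf e_0=2\mathcal A\,\mathbf e_0$ with $|\mathcal A|\lesssim\tau\varepsilon/\sigma$. The Cauchy transform of $\mathcal A$ is uniformly small. Hence $\mathbf e=e^{-\mathcal C\mathcal A}\mathbf e_0$ satisfies $\bar D\mathbf e=0$ and $|\mathbf e|\sim\sigma^{-2}$.

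Write $V=h\,\mathbf e$ on $B_1$, and set
$$h_1(\zeta)=\frac1\pi\int_{B_1}\Big(\frac{\varepsilon^2+\zeta\bar\zeta'}{\varepsilon^2+|\zeta'|^2}\Big)^2\frac{\bar\partial h(\zeta')}{\zeta-\zeta'}\,d\zeta' .$$
Since $|\varepsilon^2+\zeta\bar\zeta'|\le\sigma(\zeta)\sigma(\zeta')$, Young's inequality gives $\|h_1\mathbf e\|_{L^4(B_1)}\lesssim\|V\|_*$.

The function $h-h_1$ is holomorphic, with $L^2(B_1)$ norm $O(\|V\|_*)$. Let $\pi V$ be its first-order Taylor polynomial at $0$, multiplied by $\mathbf e$. Then $\pi$ is a linear map into a space of real dimension four, and
$$\|V-\pi V\|_{L^4(B_{1/2})}\lesssim\|V\|_*.$$

In particular, $\|V-\pi V\|_{L^2(B_\rho)}\lesssim\rho^{1/2}\|V\|_*$. Fix a small $\rho$. By (P), $\|\pi(\mathbf c\cdot\psi)\|_{L^2(B_\rho)}\gtrsim|\mathbf c|$ for large $\tau$. We can therefore solve $\pi(\mathbf c\cdot\psi)=\pi V$ with $|\mathbf c|\lesssim\|V\|_*$.

Then $\pi V^\sharp=0$, which gives the $L^4$ bound on $B_{1/2}$. On $B_1\setminus B_{1/2}$ the bound follows from the ellipticity of $\bar D$. ∎

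### 4.3 Compactness

Let $\Phi$ be a $\mathbb C$-valued eigenfunction of $-\mathcal L_0$ with eigenvalue $\kappa_\Phi$. Put $\Psi_\Phi=(e_3\times\Phi)\times U$, so that $\Psi_\Phi\to\Phi$ in $L^2(\gamma)$. Also define
$$\mathcal D(V,\Psi)=\langle V,\mathcal P\Psi\rangle-2Q(V,\Psi).$$

**Lemma 5.** *There is a constant $C_0$, independent of the sector, with the following property. Fix a sector. Along a sequence $\tau\to\infty$, let $VY$ be smooth compactly supported sections with $\|V\|_*^2+\nu\|V/r\|^2$ bounded. Along a subsequence,*
$$V-\mathbf c\cdot\psi\to V_\infty\quad\text{in }L^2(\gamma),$$
*for some $\mathbf c\in\mathbb R^4$ and $V_\infty Y\in H^1(\gamma;\mathbb C)$. Moreover:*

*(a) $\liminf Q(VY)\ge\|\nabla(V_\infty Y)\|^2+(\bar\nu-C_0)|\mathbf c|^2$.*

*(b) $\mathcal D(VY,\Psi_\Phi)\to-\kappa_\Phi\langle V_\infty Y,\Phi\rangle$ for each eigenfunction $\Phi$ in the sector.*

*(c) $\limsup\big|\big(\mathcal D(VY,\psi_jY)\big)_{j=1}^4+\bar\nu\,\mathbf c\big|\le C_0|\mathbf c|$.*

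*Proof.* Apply Lemma 4, and pass to a subsequence along which the coefficients converge to $\mathbf c$. The remainders $V^\sharp$ are bounded in $H^1_{\rm loc}$ off $\Sigma$ and in $L^4(B_1)$. They are tight at infinity by (4.3). So a subsequence converges in $L^2(\gamma)$ to some $V_\infty$. Since $U\to e_3$ off $\Sigma$, the limit takes values in $e_3^\perp$.

Off $\Sigma$ we have $\bar DV\rightharpoonup2\bar\partial V_\infty$. Since $V_\infty\in L^4(B_1)$, the point $\zeta=0$ is removable for $\bar\partial$. Thus $\bar\partial V_\infty\in L^2(B_1)$, and $V_\infty Y\in H^1(\gamma)$.

*Limits of $Q$.* We pass to the limit in (4.2), term by term.

* The two gradient terms are weakly lower semicontinuous.
* In the mixed terms, $\nabla(\chi w)\,V$ converges strongly, because $\nabla w(0)=0$.
* The concentrated part contributes $\bar\nu|\mathbf c|^2$ to the angular term.
* It contributes $O(|\mathbf c|^2)$ to the other zeroth-order terms.

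With $U=e_3$ and $\mathcal V=0$, the expression (4.2) equals $\|\nabla(V_\infty Y)\|^2$. This proves (a).

By (2.8) and (3.15), $\bar D\Psi_\Phi\to2\bar\partial\Phi$ strongly in $L^2$ on $\{s<1\}$. Also $D\Psi_\Phi\to\nabla\Phi$ in $L^2(\gamma)$ on $\{s\ge\frac12\}$. The polarized form of (4.2), together with (P), therefore gives
$$Q(VY,\Psi_\Phi)\to\kappa_\Phi\langle V_\infty Y,\Phi\rangle,\qquad Q(VY,\psi_jY)=\bar\nu\,\mathbf c_j+O(|\mathbf c|)+o(1). \tag{4.4}$$

*The term $\mathsf T$.* Let $\Phi$ be axisymmetric, $\mathbb C$-valued and bounded in $C^2(B_1)$. Then $|\mathsf T[\Phi]|\lesssim\omega^2/\sigma$ on $B_1$. We pair $\chi\mathsf T[\Phi]$ with each part of $V$.

* Its $L^{4/3}$ norm is $O(\varepsilon^{1/2})$, which controls the pairing with $V^\sharp$.
* The pairings with $\psi_3$ and $\psi_4$ are $O(\tau^{-1/2})$, since $|\psi_3|\lesssim\omega/(\varepsilon\sqrt\tau)$.
* By (2.5), the pairings with $\psi_1$ and $\psi_2$ are real parts of integrals of the form (3.8), up to $O(\tau^2\varepsilon^2)$. So they are $O(\varepsilon)$.

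Hence
$$|\langle V,\chi\mathsf T[\Phi]\rangle|+|\langle V,\mathbf i\chi\mathsf T[\Phi]\rangle|\le C\tau^{-1/2}\big(|\mathbf c|+o(1)\big). \tag{4.5}$$

*Conclusion.* By (2.8), (3.3) and (4.5),
$$\langle VY,\mathcal P\Psi_\Phi\rangle\to\kappa_\Phi\langle V_\infty Y,\Phi\rangle.$$
Together with (4.4), this proves (b).

For (c) we use three facts:
$$\mathcal PU_1=b_1'U_1,\qquad (\partial_\tau-\mathcal L)(aH)=O(\varepsilon)\ \text{ on }B_1,\qquad |\mathcal P(\mathbf iV)-\mathbf i\mathcal PV|\lesssim|V|.$$
The last one follows from (2.7). With (2.8) and (P), they give
$$\mathcal P\psi_j=O(|\psi_j|)+o_{L^2}(1)+E_j,$$
where
$$E_1=E_2=0,\qquad E_3=-\frac{2c_3\,\chi\mathsf T[aH]}{\varepsilon\sqrt\tau},\qquad E_4=\mathbf iE_3.$$
Since $|a|\lesssim\tau\varepsilon$, (4.5) bounds $|\langle V,E_j\rangle|$ by $C|\mathbf c|+o(1)$. Thus
$$\langle VY,\mathcal P(\psi_jY)\rangle=\bar\nu\,\mathbf c_j+O(|\mathbf c|)+o(1).$$
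Together with (4.4), this proves (c). None of the $O(|\mathbf c|)$ constants depends on the sector. ∎

### 4.4 A cone condition

For $m\geq3$ the gaps between consecutive values of $\bar\nu$ tend to infinity. So in all cases we can choose $N\in\frac14+\frac12\mathbb N$ with
$$N>2(m+4)\kappa,\qquad |N-\bar\nu|\ge3C_0+1\ \text{ in every sector}.$$
Let $\Psi_1,\dots,\Psi_M$ be the following finite family of sections:

* the $\Psi_\Phi$, where $\Phi$ runs through a real-orthonormal basis of the $\mathbb C$-valued eigenfunctions with $\kappa_\Phi<N$, each chosen within one sector;
* the $\psi_jY$, for $1\le j\le4$ and all sectors with $\bar\nu<N$.

This family is asymptotically orthonormal. For a section $V$, put $\mathsf c_j=\langle V,\Psi_j\rangle$. Let $C_1=N+C_0+1$ and $K=64C_1$.

**Proposition 6.** *For large $\tau$ and all smooth compactly supported sections $V$,*
$$Q(V)-N\|V\|^2+C_1|\mathsf c|^2\ge\tfrac18\|V\|^2, \tag{4.6}$$
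$$Q(V)-N\|V\|^2+K\sum_j\mathsf c_j\big(\mathcal D(V,\Psi_j)+N\mathsf c_j\big)\ge\tfrac18\|V\|^2. \tag{4.7}$$

*Proof.* Both inequalities split over sectors. By (4.3) and $\|V\|^2\le\|rV\|\,\|V/r\|$,
$$Q(VY)\ge(C^{-1}\sqrt\nu-C)\|V\|^2.$$
This settles all but finitely many sectors.

Fix one of the remaining sectors. Suppose that one of the inequalities fails along a sequence $\tau\to\infty$, with $\|V\|=1$. Lemma 5 implies that, for large $\tau$, the functionals $\mathcal D(\cdot,\Psi_j)$ are uniformly bounded in the norm $(\|V\|_*^2+\nu\|V/r\|^2)^{1/2}$. By (4.3), the sequence is therefore bounded in that norm. So Lemma 5 applies, and $\|V_\infty\|^2+|\mathbf c|^2=1$.

Expand $V_\infty Y$ in eigenfunctions. The lower limit of the left side is at least a weighted sum of the squared components of $(V_\infty,\mathbf c)$, with the following weights.

| Component | Weight in (4.6) | Weight in (4.7) |
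|---|---|---|
| $\kappa_\Phi>N$ | $\kappa_\Phi-N$ | $\kappa_\Phi-N$ |
| $\kappa_\Phi<N$ | $\kappa_\Phi-N+C_1$ | $(K-1)(N-\kappa_\Phi)$ |
| $\mathbf c$, if $\bar\nu>N$ | $\bar\nu-N-C_0$ | $\bar\nu-N-C_0$ |
| $\mathbf c$, if $\bar\nu<N$ | $\bar\nu-N-C_0+C_1$ | $(K-1)(N-\bar\nu)-(K+1)C_0$ |

Every weight is at least $\frac14$, which is a contradiction. ∎

## 5. Proof of the Theorem

### 5.1 Transplanting $U$ to $\Omega$

We choose $\delta>0$ small in terms of $K$, then $\varrho>0$ small, then $T$ small. We require that $\{|X|\le2\varrho\}$ lies in $\Omega$, that (1.1) agrees with (2.1) there, and that $e^{-\kappa\tau}\langle y\rangle^k\le\delta/10$ there.

Put $\tau_1=-\log T$, $\eta=\chi(|X|/\varrho)$ and $\mathcal N=\{|y|\le R\}$. In this subsection $o(1)$ refers to $T\to0$, uniformly in $\tau\ge\tau_1$.

For $\theta\in\mathbb R^M$ with $|\theta|\le1$, let $u$ solve (1.1) with initial datum the radial projection to $S^2$ of
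$$\eta\Big(U+e^{-N\tau_1}\sum_j\theta_j\Psi_j\Big)\Big|_{\tau=\tau_1}+(1-\eta)e_3 .$$
The polynomials in the $\Psi_j$ have degree at most $2N-\frac12$. Also $\sigma^l|\nabla^l\psi_j|\lesssim_l1/\varepsilon$. So the perturbation of $U$ is $o(1)$ on the support of $\eta$, and so are its derivatives of order $l$ weighted by $\min(\sigma,1)^l$.

Define
$$V=\eta\,\Pi u,\qquad E=e^{2N\tau}\|V\|^2,\qquad \mathcal I=e^{2N\tau}\big(K|\mathsf c|^2-\|V\|^2\big).$$
At $\tau_1$ we have
$$e^{N\tau_1}\mathsf c=\theta+o(1),\qquad E=|\theta|^2+o(1). \tag{5.1}$$
Consider an interval starting at $\tau_1$ on which $\mathcal I\le1$ and
$$|u-U|\le\delta\ \text{ on }\mathcal N,\qquad |u-e_3|\le\delta\ \text{ on }\Omega\setminus\mathcal N,\qquad E\le2 . \tag{5.2}$$

**Regularity.** Lemma 1 gives $|\nabla_y^ju|\lesssim\varepsilon^{-j}$ on $\mathcal N$ for $j\le2$. It also gives $|\nabla_yu|+|\nabla_yU|\lesssim\delta$ on $\{|X|\le\varrho\}\setminus\mathcal N$, and interior gradient bounds in the rest of $\Omega$.

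In a collar of $\partial\Omega$, the function $\vartheta=\arccos u^3$ is subcaloric. It vanishes initially and on $\partial\Omega$. A harmonic barrier gives $|u-e_3|\lesssim\operatorname{dist}(x,\partial\Omega)$, and Lemma 1 then bounds $\nabla_xu$ there. So $u$ stays smooth as long as (5.2) holds and $t<T$.

**Pointwise bounds.** Let $\phi=u-U$. Then $|\phi|\le2|\Pi u|$ on the support of $\eta$. By the Gagliardo–Nirenberg inequality and the choice of $N$,
$$\|\phi\|_{C^1(\mathcal N)}\lesssim\|\phi\|_{L^2(\mathcal N)}^{\frac2{m+4}}\|\phi\|_{C^2(\mathcal N)}^{\frac{m+2}{m+4}}\lesssim e^{-\frac{2N\tau}{m+4}}\varepsilon^{-2}\lesssim\varepsilon^2 . \tag{5.3}$$
The maximum principle for $\vartheta$ on $\Omega\setminus\mathcal N$ then gives $|u-e_3|\le\delta/2$ there. So the first two bounds in (5.2) improve.

**Integral bounds.** From (2.7) and $u\cdot U=1-\frac12|\phi|^2$ we obtain the exact identity
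$$\mathcal P(\Pi u)=\big(|\nabla u|^2-|\nabla U|^2\big)\Pi u-2\sum_{l=1}^m(\phi\cdot\partial_{y_l}\phi)\,\partial_{y_l}U .$$
The right side is bounded by $C|\nabla\phi|\,(|\nabla u|+|\nabla U|)\,|\Pi u|$. The coefficient of $|\Pi u|$ is $O(\varepsilon)$ on $\mathcal N$ and $O(\delta^2)$ outside.

The terms involving derivatives of $\eta$ are bounded. They are supported in $\{|y|\ge\varrho e^{\tau/2}/2\}$, so their $L^2(\gamma)$ norm is $o(e^{-N\tau})$. Therefore
$$e^{N\tau}\|\mathcal PV\|\le C\delta^2+o(1).$$
Now (4.1) and Proposition 6 give
$$\tfrac12\dot E\le-\tfrac18E+\tfrac1{64}(\mathcal I+E)+C\delta^2+o(1),$$
$$\tfrac12\dot{\mathcal I}\ge\tfrac18E-CK\delta^2-o(1).$$
The first inequality prevents $E$ from reaching $2$. If $\mathcal I=1$, then $E\ge1/(4K)$, because $|\mathsf c|\le2\|V\|$. For small $\delta$, the second inequality then gives $\dot{\mathcal I}>0$.

**Shooting.** Suppose that for every $\theta$ there is a first time $\tau_e<\infty$ with $\mathcal I\ge1$. Then $\theta\mapsto e^{N\tau_e}\mathsf c(\tau_e)$ is continuous and never zero. On $|\theta|=1$, (5.1) shows that $\tau_e=\tau_1$ and that this map equals $\theta+o(1)$. This contradicts the Brouwer degree.

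Hence, for some $\theta$, the solution exists on $[0,T)$ and satisfies (5.2) and (5.3) throughout.

### 5.2 Asymptotics

Fix this solution. Constants may now depend on $T$.

On $\{|y|\ge R,\ |X|\le\varrho\}$, compare $\vartheta$ with a multiple of $\mathcal B_1$. Near $|y|=R$ use (5.3) and (H3). This gives
$$|u-e_3|\le C|X|\qquad(|y|\ge R-1,\ |X|\le\varrho).$$
Apply Lemma 1 on cylinders whose radius is a small multiple of $|X|$. Together with the bounds away from $\Gamma$ in §5.1, this yields
$$\sup_{t<T}\ \sup_{\Omega\setminus\mathcal N}|\nabla_xu|<\infty. \tag{5.4}$$
The set $\mathcal N$ shrinks to $\Gamma$ as $t\to T$. So these two bounds and interior regularity prove assertion 1.

On $\mathcal N$, combine (5.3), (3.2)–(3.4) and Proposition 3. They give
$$\|u-W_{\alpha\varepsilon,0}\|_{L^\infty}+\varepsilon\|\nabla_y(u-W_{\alpha\varepsilon,0})\|_{L^\infty}+\|\nabla_y(u-W_{\alpha\varepsilon,0})\|_{L^2(dy)}\to0. \tag{5.5}$$
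Put $\lambda=|\alpha|\,\varepsilon\sqrt{T-t}$. This is the rate in the Theorem, with $c=|\alpha|$.

The maps $W_{\alpha\varepsilon,0}$ and $W(\mathbf z/\lambda)$ differ by a constant orthogonal transformation of the target that fixes $e_3$. Such a transformation preserves (1.1), and we apply it to $u$.

On $\mathcal N$ we have $u_*\to e_3$ uniformly. Outside $\mathcal N$, both $W(\mathbf z/\lambda)-e_3$ and $u-u_*$ tend to zero uniformly. With (5.4), (5.5) and $\max|\nabla W|=2\sqrt2$, this proves assertion 2. It also shows that every point of $\Gamma$ is singular.

Finally, (5.5) gives $|\nabla_yu|^2dy\rightharpoonup8\pi\mathcal H^{m-2}|_\Sigma$ on $\mathcal N$. Returning to the variable $X$ multiplies this measure by $(T-t)^{(m-2)/2}$. So the energy in $\mathcal N$ converges to $8\pi\mathcal H^{n-2}|_\Gamma$ if $m=2$, and to zero if $m\ge3$. Outside $\mathcal N$, (5.4) allows dominated convergence. This proves assertion 3. ∎

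**Remark.** If $m\ge3$ and $\Omega$ is also invariant under rotations of $x'$, Section 5 can be carried out in the sector $Y=1$ alone. The solution then has that symmetry too. For $n=3$ and $d=0$, this gives the collapsing ring within the axisymmetric class considered in [5].
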